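\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\g{\mathfrak{g}}
\def\n{\mathfrak{n}}
\def\cB{\mathcal{B}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\fX{\mathfrak{X}}
\def\fZ{\mathfrak{Z}}
\def\Nt{\widetilde{\mathcal{N}}}
\def\Tr{\operatorname{Tr}}
\def\GL{\operatorname{GL}}
\def\Ad{\operatorname{Ad}}
\def\ad{\operatorname{ad}}
\def\Lie{\operatorname{Lie}}
\def\Hom{\operatorname{Hom}}
\def\RHom{\operatorname{RHom}}
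\def\RG{\mathrm{R}\Gamma}
\def\Lot{\otimes^{\mathbf{L}}}

\begin{document}

\title{Trace decategorification and the local Langlands correspondence in families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We identify the Emerton--Helm family of representations of $\GL_n$ with a categorical trace, the coherent Springer sheaf, and prove the conjecture of E.\ Hellmann that this family interpolates the modified local Langlands correspondence at every point.
\end{abstract}

\section{Introduction}

The trace, or zeroth Hochschild homology, of a category receives a map from the Grothendieck group, which sends an object to the class of its identity. For categorified quantum $\mathfrak{sl}_2$ and $\mathfrak{sl}_3$ this map is an isomorphism \cite{BHLZ,Ziv}. Here we prove a statement of the same kind for the Springer resolution, and use it to answer a question about $p$-adic groups.

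Let $F$ be a $p$-adic field whose residue field has $q$ elements. Let $G=\GL_n(\C)$ and $\g=\Lie G$. The Langlands parameters of the principal block of $\GL_n(F)$ form the scheme
\begin{equation}
\label{X}
X=\{(\varphi,N)\in G\times\g \mid q\Ad(\varphi)N=N\}.
\end{equation}
To a point $x\in X$ one attaches a representation $\Pi(x)$, parabolically induced from twisted Steinberg representations. It is the dual form of the modified Langlands correspondence of Breuil and Schneider \cite{BS}. The work of Emerton and Helm \cite{EH,Helm} provides a family $\cV$ of representations over $X$ with the fibres $\Pi$ at the generic points. Hellmann conjectured in \cite[Section 4]{Hel} that all of its fibres are of this form. This is our main result (Theorem \ref{Final}).

\begin{thm*}
For every $n$ and every $x\in X$, the fibre of $\cV$ at $x$ is isomorphic to $\Pi(x)$.
\end{thm*}

The same then holds in every Bernstein block (Corollary \ref{blocks}). The difficulty is that $\cV$ is not flat, and its definition gives little control of the fibres where components of $X$ meet. We get this control from a second description of $\cV$. The coherent Springer sheaf $\cS$ of \cite{BCHN,Hel,Zhu} is a complex on $X$. Its derived restriction to a fixed $\varphi$ is the Hochschild homology of the Springer resolution, twisted by $(\varphi,q)$. We write $I$ for an Iwahori subgroup. The following was also predicted in \cite{Hel} (Theorem \ref{Comp}).

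\begin{thm*}
There is an isomorphism $\cV^I\cong\cS$. In particular, $\cV^I$ is a maximal Cohen--Macaulay module on $X$.
\end{thm*}

The closest earlier results that we know are these.
\begin{itemize}
\item Emerton and Helm \cite{EH} describe the fibres of their families under hypotheses on the components through the point and on the ranks of the powers of $N$.
\item Hellmann \cite{Hel} compares $\cV^I$ with $\cS$ on the regular locus, where $(\varphi,N)$ preserves only finitely many flags, and treats $\GL_2$ completely.
\item Ben-Zvi, Chen, Helm and Nadler \cite{BCHN} prove that the derived endomorphism algebra of $\cS$ is the affine Hecke algebra.
\item Propp \cite{Pro} proves, for every reductive group, that $\cS$ lies in degree zero. For the Lie algebra version with $q=1$ this is due to Ginzburg \cite{Gin}.
\end{itemize}

What has to be added is that $\cS$ is generated by its invariant sections, together with a bound on its fibres. Both follow from Theorem \ref{Trace}: the traces of the fixed loci in the Springer resolution are generated, over the ring of functions, by classes of identity morphisms.

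The proof of this resembles an argument of \v Zivkovi\'c \cite{Ziv}. There a diagram on a cylinder is turned repeatedly, at the cost of terms that are smaller in an inductive order, until it is expressed in an upper-triangular basis. Our triangular objects are Schubert cells, and what we turn is the monodromy of a local system on a cell. Each step costs terms supported on smaller cells, and a full turn is multiplication by an equation of the boundary. The outcome is Proposition \ref{Schubert}.

\begin{prop*}
Let $\rho$ be a resolution of a Schubert variety which is an isomorphism over the open cell, and assume that the complement $D$ of the cell is a simple normal crossing divisor. Then
\begin{equation*}
R^a\rho_*\big(\Omega^p(\log D)(-D)\big)=0\quad\text{for }a>p.
\end{equation*}
\end{prop*}

Vanishing in the range $a>p$ was found by Broer \cite{Bro} for flag varieties and by Brion \cite{Bri} for log homogeneous varieties. The proposition is also close, through Koszul duality, to the Cohen--Macaulay theorem of Bezrukavnikov and Riche \cite{BR}. The idea of following a Hodge filtration while the monodromy varies comes from Davis and Vilonen \cite{DV}. We carry it out with cyclic coverings as in \cite{EV}. The method is Hodge theoretic, and we prove nothing about coefficients of positive characteristic.

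\section{Traces of varieties and Hodge modules}

This section fixes notation and gives two general tools. All varieties are complex, and sheaves on an affine variety are identified with modules. The fibre of a module $M$ at a point $x$ is written $M(x)$. A complex is called \emph{connective} if its cohomology sheaves vanish in positive degrees. Connective complexes are closed under extensions, direct summands and the shift $[1]$.

\subsection{Smooth varieties}

\begin{defn}
The \emph{trace} of a smooth variety $Z$ is
\begin{equation*}
\Tr(Z):=\bigoplus_p H^p(Z,\Omega_Z^p).
\end{equation*}
\end{defn}

By the Hochschild--Kostant--Rosenberg theorem this is the zeroth Hochschild homology of the category of perfect complexes on $Z$. The class of the identity of a vector bundle is its Chern character. If $Z$ is a disjoint union of flag varieties and $E$ is an affine space, then
\begin{equation}
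\label{flag}
\Tr(Z\times E)=H^*(Z,\C)\otimes\C[E]=K_0(Z)\otimes_\Z\C[E].
\end{equation}

\subsection{Mixed Hodge modules}

Let $M$ be a bounded complex of algebraic mixed Hodge modules on a smooth variety $Y$. All functors on such complexes are derived, and $\Q_Y$ is the constant object with underlying sheaf in degree zero. Using the graded pieces of the de Rham complex for the Hodge filtration, we put
\begin{equation*}
\Phi(M):=\bigoplus_p \operatorname{gr}_{-p}\operatorname{DR}(M)[2p]\in D^b_{\rm coh}(Y).
\end{equation*}
We need the following facts from Saito's theory (see \cite[2.3.7]{Sa1}, \cite[3.11, 3.27 and Section 4]{Sa2} and \cite{Sa3}).

\begin{enumerate}
\item[(H1)] The functor $\Phi$ is triangulated. It commutes with restriction to open subsets and with proper direct images. Moreover $\Phi(M(-1))=\Phi(M)[2]$.
\item[(H2)] We have $\Phi(\Q_Y)=\bigoplus_p\Omega^p_Y[p]$. For a smooth closed $Z\subset Y$, the morphism $\Q_Y\to\Q_Z$ induces restriction of forms. Also $\Phi(M\boxtimes\Q_{\C^\times})=\Phi(M)\boxtimes(\cO\oplus\Omega^1[1])$.
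\item[(H3)] Let $j$ be the inclusion of the complement of a simple normal crossing divisor $D$. Let $\cL$ be a variation of type $(0,0)$ with finite monodromy on this complement. Let $\cL^{\geq0}$ and $\cL^{>0}$ be the Deligne extensions of $\cL\otimes\cO$ with residues in $[0,1)$ and $(0,1]$. Then
\begin{equation*}
\Phi(j_*\cL)=\bigoplus_p\Omega^p(\log D)\otimes\cL^{\geq0}[p],\qquad
\Phi(j_!\cL)=\bigoplus_p\Omega^p(\log D)\otimes\cL^{>0}[p].
\end{equation*}
\item[(H4)] If the cohomology sheaves of the constructible complex underlying $M$ are local systems, they are variations of mixed Hodge structure. Then $M$ is an iterated extension of the objects $\cL[-k]$, where $\cL$ runs over the weight graded pieces of the $k$-th cohomology sheaf.
\end{enumerate}

In particular, if $Z$ is smooth and $\pi\colon Z\to E$ is a projective map to an affine space, then
\begin{equation}
\label{PhiZ}
H^i\Phi(\pi_*\Q_Z)=\bigoplus_pH^{p+i}(Z,\Omega^p_Z),\qquad H^0\Phi(\pi_*\Q_Z)=\Tr(Z).
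\end{equation}

We also use the \emph{contraction principle} \cite{Spr}. If $\C^\times$ contracts an affine space to a point, then the cohomology of an equivariant constructible complex maps isomorphically to its stalk at that point.

\subsection{Tools for bounding the trace}

Let $Y$ be smooth, and let $j\colon C\to Y$ be a smooth locally closed subvariety. Suppose that $f\in\C[Y]$ satisfies $C=\overline C\cap\{f\neq0\}$. For $m\geq1$, let $\cK$ be the direct image of $\Q$ under the covering $r^m=f$ of $C$. Let $\partial\cK$ be the cone of $j_!\cK\to j_*\cK$.

\begin{prop}
\label{turn}
Let $m$ be sufficiently divisible. If $\Phi(\partial\cK)$ is connective, then so is $\Phi(j_!\cK)$.
\end{prop}

\begin{proof}
Choose a projective resolution $\rho\colon\widehat C\to\overline C$ which is an isomorphism over $C$, such that $D=\widehat C\setminus C$ has simple normal crossings. The divisor $\Delta$ of $\rho^*f$ has support $D$. We take $m$ divisible by all multiplicities of $\Delta$. For $k\in\Z$ put
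\begin{equation*}
A_k:=R\rho_*\bigoplus_p\Omega^p_{\widehat C}(\log D)\big(\lfloor k\Delta/m\rfloor\big)[p]\in D^b_{\rm coh}(Y).
\end{equation*}
Inclusions of sheaves give morphisms $A_{k-1}\to A_k$.

We have $\cK\otimes\cO_C=\bigoplus_{k=0}^{m-1}\cO_C\,r^k$, with connection $\nabla r^k=\frac km\frac{df}f\,r^k$. The extension of the $k$-th summand with residues in $[0,1)$ is $\cO(\lfloor k\Delta/m\rfloor)r^k$. The one with residues in $(0,1]$ is $\cO(\lceil k\Delta/m\rceil-D)r^k$. By the choice of $m$,
\begin{equation*}
\lceil k\Delta/m\rceil-D=\lfloor(k-1)\Delta/m\rfloor.
\end{equation*}
Apply (H3) on $\widehat C$. For each $p$, the morphism from the $!$-extension to the $*$-extension gives a map of vector bundles which is the identity over $C$. So it is the inclusion. By (H1), the morphism $\Phi(j_!\cK)\to\Phi(j_*\cK)$ is therefore the direct sum of the morphisms
\begin{equation*}
A_{k-1}\to A_k,\qquad 0\leq k\leq m-1.
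\end{equation*}
By assumption all their cones are connective. Hence so is the cone of the composite $A_{-1}\to A_{m-1}$.

Multiplication by $f$ identifies $A_{m-1}$ with $A_{-1}$, and the composite becomes the endomorphism $f$ of $A_{-1}$. Thus $f$ acts surjectively on the cohomology sheaves of $A_{-1}$ of positive degree. These sheaves are coherent. They vanish where $f\neq0$, because there $A_{-1}=\bigoplus_p\Omega_C^p[p]$ and $C$ is closed. So they are killed by a power of $f$, and must be zero. Hence $A_{-1}$ is connective, and then so are $A_0,\dots,A_{m-1}$.
\end{proof}

\begin{lem}
\label{slice}
Let $\pi\colon Z\to E$ be a projective map from a smooth variety to an affine space, with $H^a(Z,\Omega^p_Z)=0$ for $a>p$. Let $\Sigma\subset E$ be an affine subspace transversal to $\pi$, and let $Z_\Sigma=\pi^{-1}(\Sigma)$. Then restriction gives an isomorphism
\begin{equation*}
\Tr(Z)\otimes_{\C[E]}\C[\Sigma]\cong\Tr(Z_\Sigma).
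\end{equation*}
\end{lem}

\begin{proof}
By transversality, $\RG(\Omega_Z^p|_{Z_\Sigma})=\RG(\Omega^p_Z)\Lot_{\C[E]}\C[\Sigma]$. This complex has no cohomology above degree $p$, and its cohomology in degree $p$ is $H^p(Z,\Omega^p_Z)\otimes_{\C[E]}\C[\Sigma]$.

We show by induction on $p$ that $\Omega^p_Z|_{Z_\Sigma}\to\Omega^p_{Z_\Sigma}$ is an isomorphism on $H^a$ for $a\geq p$. The conormal bundle of $Z_\Sigma$ is trivial. So the kernel of this surjection is filtered by copies of $\Omega^b_{Z_\Sigma}$ with $b<p$. By induction these have no cohomology in degrees $\geq p$, and the claim follows.
\end{proof}

\section{The Emerton--Helm family}

In this section we recall the family $\cV$ and describe its Iwahori invariants as a coordinate ring.

\subsection{Parameters and flags}

Let $T\subset B\subset G$ be the diagonal torus and the upper triangular Borel subgroup. Let $\cB$ be the variety of complete flags $V_\bullet$ in $\C^n$. The group $G\times\C^\times$ acts on $X$ by conjugation and by scaling $N$.

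The scheme $X$ is reduced and of pure dimension $n^2$ \cite[Section 2]{Hel}. At each of its points $N$ is nilpotent. Its irreducible components are the closures of the loci where $N$ has a given Jordan type $(n_1,\dots,n_r)$. We put
\begin{equation*}
d(N):=\frac{n!}{n_1!\cdots n_r!}.
\end{equation*}

If $\varphi$ is semisimple, $(\varphi,N)$ is a direct sum of indecomposable pairs, called \emph{segments}. On a segment $N$ has a single Jordan block, and the unique $N$-stable flag orders the eigenvalues of $\varphi$. We can rescale $\varphi$ separately on each segment, so $\varphi$ has distinct eigenvalues at the generic points of $X$.

Let
\begin{equation*}
\widetilde X:=\{(V_\bullet,\varphi,N)\in\cB\times X\mid \varphi V_i=V_i,\ NV_i\subset V_{i-1}\}.
\end{equation*}
The eigenvalues of $\varphi$ on the lines $V_i/V_{i-1}$ give a point of $T$. We get a proper map $\widetilde X\to X\times_{T/S_n}T$. Let $\fX$ be its image, with the reduced structure. Let $\fX'\subset\fX$ be the reduced union of those components which dominate a component of $X$.

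If $\varphi$ has distinct eigenvalues, a $\varphi$-stable flag is an ordering of its eigenlines. So the points of $\fX$ over $(\varphi,N)$ are the $d(N)$ shuffles of the ordered lists of eigenvalues of the segments.

\subsection{The modified Langlands correspondence}

Taking $I$-invariants identifies the principal block of smooth representations of $\GL_n(F)$ with the category of modules over the affine Hecke algebra $\cH$. This algebra contains the Bernstein subalgebra $\C[T]$, and its centre is $\fZ=\C[T]^{S_n}$. The characteristic polynomial of $\varphi$ makes $\C[X]$ a $\fZ$-algebra.

A segment corresponds to an unramified twist of a Steinberg representation. We use the unitary normalization. We order the coordinates of $T$ so that the weight of $\C[T]$ on the $I$-invariants of this representation is the ordered list of eigenvalues of the segment.

Let $x=(\varphi,N)\in X$, and let $s$ be the semisimple part of $\varphi$. The modified Langlands correspondence attaches to $x$ the standard module $\mathrm{LL}^{\rm mod}(x)$. This is the normalized parabolic induction of the representations attached to the segments of $(s,N)$, taken in the Langlands order. Using contragredients on both sides, we put
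\begin{equation*}
\Pi(x):=\mathrm{LL}^{\rm mod}(x^\vee)^\vee .
\end{equation*}
It is induced from the same segments in the opposite order.

Let $\Gamma$ be the component in the principal block of the Gelfand--Graev representation, the compact induction of a nondegenerate character of a maximal unipotent subgroup. We use three known facts.
\begin{enumerate}
\item[(R1)] The module $\Gamma^I$ is induced from the sign character of the finite Hecke algebra \cite{CS1}. In particular it is free of rank one over $\C[T]$.
\item[(R2)] The representation $\Pi(x)$ is a quotient of $\Gamma$, by a map which is unique up to a scalar. This is dual to the injectivity of the Whittaker model of a standard module \cite{JS}.
\item[(R3)] For any order of the segments, the $I$-invariants of the induced representation have dimension $d(N)$. Their generalized $\C[T]$-weights are the shuffles of the segments \cite{BZ}.
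\end{enumerate}
These facts hold over any algebraically closed field of characteristic zero in which $q^{1/2}$ is chosen. So they apply at the geometric generic points $\bar\eta$ of $X$.

\subsection{The family $\cV$}

\begin{defn}[{\cite{Helm}, \cite[Section 4]{Hel}}]
\label{DefV}
The \emph{Emerton--Helm family} $\cV$ is the image of the map
\begin{equation*}
\Gamma\otimes_\fZ\C[X]\longrightarrow\prod_\eta\Pi(\bar\eta)
\end{equation*}
given by (R2), where $\eta$ runs over the generic points of $X$.
\end{defn}

By (R1) we identify $\Gamma^I\otimes_\fZ\C[X]$ with $\C[X\times_{T/S_n}T]$.

\begin{lem}
\label{coord}
As a quotient of $\C[X\times_{T/S_n}T]$, the module $\cV^I$ equals $\C[\fX']$.
\end{lem}

\begin{proof}
The map $X\times_{T/S_n}T\to X$ is \'etale over $\eta$. So $\Pi(\bar\eta)^I$ is a quotient module of a product of fields, and is determined by its support. By (R3) this support is the fibre of $\fX$ over $\bar\eta$. Hence a function maps to zero in $\cV^I$ exactly when it vanishes on all these fibres, that is, on $\fX'$.
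\end{proof}

\begin{lem}
\label{lower}
If $h\in\C[X\times T]$ vanishes on $\fX$, then $h(x,-)\in\C[T]$ annihilates $\Pi(x)^I$ for every $x\in X$.
\end{lem}

\begin{proof}
Write $x=(su,N)$, where $su$ is the Jordan decomposition. Then $u$ lies in the automorphism group of $(s,N)$. This group is connected, being the group of units of an algebra. Choose a Borel subgroup of it which contains $u$, and a maximal torus $A$ of this Borel subgroup. By the Krull--Schmidt theorem, $A\cong(\C^\times)^r$ is the group of scalars on the summands of a decomposition of $(s,N)$ into segments.

Consider the morphism $A\to X$, $a\mapsto x_a=(sua,N)$. The semisimple part of $ua$ is conjugate to $a$ in the Borel subgroup. So the segments of $x_a$ are those of $x$, rescaled by the coordinates of $a$.

Twist the inducing representations of $\Pi(x)$ by the corresponding unramified characters, keeping their order fixed. After inducing and taking $I$-invariants, we get an $\cH\otimes\C[A]$-module which is free over $\C[A]$ and has fibre $\Pi(x)^I$ at $a=1$. For generic $a$ the eigenvalues of $sua$ are distinct. By (R3), $\C[T]$ then acts diagonalizably on the fibre at $a$, and its weights are the points of $\fX$ over $x_a$. So the pullback of $h$ to $A\times T$ acts by zero on the generic fibres. As the module is free, it acts by zero on every fibre.
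\end{proof}

\section{The coherent Springer sheaf}

\subsection{Definition}

Let $\Nt=\{(V_\bullet,N)\mid NV_i\subset V_{i-1}\}$ be the Springer resolution. It is the total space of a vector bundle $\n$ on $\cB$, of rank $e=\dim\cB$. Let
\begin{equation*}
\cW:=\{(\varphi,V_\bullet,N)\in G\times\Nt\mid\varphi V_\bullet=V_\bullet\}.
\end{equation*}
This is a smooth variety of dimension $n^2+e$, projective over $G\times\g$. The expression $q\Ad(\varphi)N-N$ is a section of $\n$ on $\cW$, with zero set $\widetilde X$. Let $\mathbf K$ be its Koszul complex.

\begin{defn}
The \emph{coherent Springer sheaf} is the complex $\cS:=\RG(\cW,\mathbf K)$ of $\C[G\times\g]$-modules.
\end{defn}

It is $G\times\C^\times$-equivariant, and its cohomology is finitely generated. Since $\mathbf K$ is a sheaf of dg algebras, there is an algebra map $\C[G\times\g\times T]\to H^0(\cS)$. The equations \eqref{X} are boundaries of global sections of $\mathbf K$. The characteristic polynomials of $\varphi$ and of the point of $T$ agree on $\cW$. So we obtain an algebra map
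\begin{equation}
\label{map}
\C[X\times_{T/S_n}T]\longrightarrow H^0(\cS).
\end{equation}
The cohomology of $\cS$ is supported on $\fX$, because $\mathbf K$ is exact outside $\widetilde X$.

The next lemma is standard (compare \cite{BCHN,Zhu}).

\begin{lem}
\label{basic}
\begin{enumerate}
\item The map \eqref{map} identifies $\C[T]$ with $H^0(\cS)^G$.
\item There is an isomorphism $\RHom_{\C[G\times\g]}(\cS,\C[G\times\g])\cong\cS[-n^2]$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\n_0$ be the nilradical of $\Lie B$. The invariant part of $\cS$ is the $B$-cohomology of the complex $\C[B\times\n_0]\otimes\Lambda^\bullet\n_0^*$. It is computed by tensoring with a second copy of $\Lambda^\bullet\n_0^*$, with the Chevalley--Eilenberg differential, and taking $T$-invariants. The weights in every factor are sums of negative roots. So the $T$-invariants are $\C[T]\subset\C[B]$, in degree zero.

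(2) The canonical bundle of $\cB$ is $\det\n$. The variables $\varphi$ and $N$ each contribute $(\det\n)^{-1}$ to the canonical bundle of $\cW$, so $\omega_\cW=(\det\n)^{-1}$. Therefore $\mathcal Hom(\mathbf K,\omega_\cW)\cong\mathbf K[-e]$. Now apply Grothendieck duality to $\cW\to G\times\g$, which has relative dimension $e-n^2$.
\end{proof}

\subsection{Restriction to a semisimple element}
\label{restr}

Fix a semisimple $s\in G$ with centralizer $L$, and put
\begin{equation*}
E:=\{N\in\g\mid q\Ad(s)N=N\},\qquad Z:=\Nt\cap(\cB^s\times E).
\end{equation*}
The fixed locus $\cB^s$ is a disjoint union of flag varieties of $L$, and $Z$ is a vector bundle over each of them. Let $\pi\colon Z\to E$ be the projection. Write $\cS_s:=\cS\Lot_{\C[G]}\C_s$.

\begin{lem}
\label{spectral}
There is an $L$-equivariant spectral sequence of $\C[\g]$-modules
\begin{equation*}
H^a(Z,\Omega^p_Z)\Longrightarrow H^{a-p}(\cS_s).
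\end{equation*}
\end{lem}

\begin{proof}
For $\varphi\in G$ let $\sigma_\varphi(V_\bullet,N)=(\varphi V_\bullet,q\Ad(\varphi)N)$. Consider the map
\begin{equation*}
G\times\Nt\to\Nt\times\Nt,\qquad(\varphi,z)\mapsto(z,\sigma_\varphi z).
\end{equation*}
As $G$ is transitive on $\cB$, this map is transversal to $\Nt\times_\cB\Nt$, and the preimage is $\cW$. Inside $\Nt\times_\cB\Nt$, the diagonal is cut out by the difference of the two vectors, which is a regular section of $\n$. So $\mathbf K$ is the derived pullback of the structure sheaf of the diagonal. Hence $\cS_s$ is the cohomology of the derived intersection of the diagonal with the graph of $\sigma_s$.

The automorphism $\sigma_s$ belongs to a torus acting on $\Nt$. So its fixed scheme is the smooth variety $Z$. The excess bundle is the cokernel of $1-d\sigma_s$ along $Z$, which is the tangent bundle of $Z$. By the excess intersection formula, the $p$-th Tor sheaf is $\Omega_Z^p$. We take the hypercohomology spectral sequence.
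\end{proof}

Since $q$ is not a root of unity, we can assign distinct integers to the eigenvalues of $s$ so that $b$ gets the successor of the integer of $a$ exactly when $b=q^{-1}a$. This gives a grading
\begin{equation}
\label{grading}
\C^n=\bigoplus_iW_i.
\end{equation}
Then $L$ is the group of graded automorphisms, and $E$ is the space of endomorphisms of degree one. The orbits of $L$ in $E$ are classified by the ranks of the maps $N^k|_{W_j}$. We will study them through Schubert cells.

\subsection{Schubert cells}

In this subsection $G$ may be any connected reductive group. Let $P\supset B$ be a parabolic subgroup, and let $U$ be the unipotent radical of $B$. Embed $G/P$ in the projective space of an irreducible representation, and let $Y$ be the cone over it with the origin removed.

For a $T$-fixed point $w\in G/P$, let $C_w=Uw$ be the Schubert cell, and let $j_w\colon Y_w\to Y$ be its preimage. Let $f_w$ be the linear coordinate dual to an extremal weight vector over $w$. We recall three facts.
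\begin{enumerate}
\item[(S1)] On $\overline{Y_w}$ the function $f_w$ is $U$-invariant and vanishes exactly outside $Y_w$. It identifies $Y_w$ with $C_w\times\C^\times$.
\item[(S2)] The open set $O_v=\{f_v\neq0\}\subset G/P$ is an affine space, contracted to $v$ by a cocharacter of $T$.
\item[(S3)] The variety $C_w\cap O_v$ is a finite disjoint union of locally closed pieces of the form $(\C^\times)^a\times\C^b$.
\end{enumerate}
For (S3), note that $C_w\cap O_v$ is the product of $C_v$ and the intersection of $C_w$ with the opposite cell of $v$ \cite{KL}. That intersection is a disjoint union of open Richardson varieties of $G/B$, and these have such a decomposition by \cite{Deo}.

We fix one integer $m$ for which Proposition \ref{turn} applies to all pairs $(Y_w,f_w)$. Let $\cK_w$ be the corresponding variation on $Y_w$. Its monodromy is the regular representation of $\Z/m$.

\begin{lem}
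\label{boundary}
For $v<w$, the complex $j_v^*j_{w*}\cK_w$ is an iterated extension of direct summands of objects $\cK_v(-p)[-k]$ with $2p\geq k$.
\end{lem}

\begin{proof}
Let $c\in\C^\times$ act on $Y$ as multiplication by $c^m$. The action of $U\times\C^\times$ lifts to the covering $r^m=f_w$ of $Y_w$, and it is transitive on $Y_v$. So the cohomology sheaves of our complex are local systems whose monodromy has order dividing $m$. A variation of type $(p,p)$ with such monodromy is a direct sum of summands of $\cK_v(-p)$. By (H4), it is enough to show that at one point of $Y_v$ the $k$-th cohomology has only Hodge types $(p,p)$ with $2p\geq k$.

Put
\begin{equation*}
R:=\{(z,r)\in(C_w\cap O_v)\times\C^\times\mid r^m=(f_w/f_v)(z)\}.
\end{equation*}
Over $O_v$, the function $f_v$ identifies $Y$ with $O_v\times\C^\times$. After extracting an $m$-th root of $f_v$, which is an \'etale base change, our covering becomes $R\times\C^\times$. So the stalk at $(v,1)$ is the stalk at $v$ of the direct image of $\Q_R$ to $O_v$. The $m$-th power of the cocharacter in (S2) acts on $R$. By the contraction principle the stalk is $H^*(R)$, as a mixed Hodge structure.

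A connected finite \'etale covering of $(\C^\times)^a\times\C^b$ is again of this form. So (S3) shows that $H^*_c(R)$ has only Hodge types $(p,p)$. The variety $R$ is smooth. Hence the same holds for $H^*(R)$ by Poincar\'e duality, and the weights of $H^k(R)$ are at least $k$.
\end{proof}

\begin{prop}
\label{Schubert}
Let $j\colon C\to G/P$ be a locally closed union of Schubert cells. Then $\Phi(j_!\Q_C)$ is connective.
\end{prop}

\begin{proof}
We first show that $\Phi(j_{w!}\cK_w)$ is connective, by induction on $\dim C_w$. The cone $\partial\cK_w$ is an iterated extension of the objects $j_{v!}j_v^*j_{w*}\cK_w$ with $v<w$. By Lemma \ref{boundary} and (H1), $\Phi(\partial\cK_w)$ is an iterated extension of summands of
\begin{equation*}
\Phi(j_{v!}\cK_v)[2p-k],\qquad v<w,\quad 2p\geq k.
\end{equation*}
These are connective by induction, so Proposition \ref{turn} applies.

The constant sheaf is a summand of $\cK_w$, so $\Phi(j_{w!}\Q)$ is connective on $Y$. The map $Y\to G/P$ is locally a product with $\C^\times$. By (H2) the proposition follows for $C=C_w$. The general case follows by extensions.
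\end{proof}

By (H1) and (H3), the case of one cell is the statement given in the introduction.

\subsection{Graded nilpotent orbits}

We return to the notation of Subsection \ref{restr}.

\begin{cor}
\label{orbits}
For every $L$-orbit $j\colon O\to E$, the complex $\Phi(j_!\Q_O)$ is connective.
\end{cor}

\begin{proof}
We use the embedding of Zelevinsky \cite{Zel}. Let $P$ be the stabilizer of the partial flag $(W_{\leq i})_i$ defined by \eqref{grading}. The flags $(uW_{\leq i})_i$, where $u-1$ strictly raises degrees, form an open affine space in $G/P$. We embed $E$ in it as the closed subspace $u=1+N$. This subspace is cut out by the $P$-stable conditions $uW_{\leq i}\subset W_{\leq i+1}$.

Let $l\leq i$, take $y\in W_{\leq l}$, and put $z=(1+N)^{-1}y$. The components of $z$ satisfy $z_{k+1}=-Nz_k$ for $k\geq l$, and $z_l$ can be any vector of $W_l$. So $z\in W_{\leq i}$ exactly when $N^{i+1-l}z_l=0$. Hence the codimension of $(1+N)W_{\leq i}\cap W_{\leq l}$ in $W_{\leq l}$ is the rank of $N^{i+1-l}|_{W_l}$.

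These ranks determine the orbit. So $O$ is the intersection of our open affine space with a locally closed $P$-stable subset of $G/P$. Such a subset is a union of Schubert cells for a Borel subgroup of $P$. Apply Proposition \ref{Schubert} and (H1).
\end{proof}

\section{The result}

The proof has three parts. We first show that $\Tr(Z)$ is generated by classes of identities and bound its fibres. Then we identify $\cS$ with $\cV^I$. Finally we compare dimensions.

\subsection{The trace of the fixed locus}

We keep the notation of Subsection \ref{restr}.

\begin{lem}
\label{onto}
For $N\in E$, the restriction $H^*(\cB^s)\to H^*(\pi^{-1}(N))$ is surjective, and its target has dimension $d(N)$.
\end{lem}

\begin{proof}
Let $\cB_N\subset\cB$ be the Springer fibre. The map $H^*(\cB)\to H^*(\cB_N)$ is surjective, and its target has dimension $d(N)$ \cite{Spa,DP}. The grading \eqref{grading} gives an action of $\C^\times$ on $\cB$ and $\cB_N$, with fixed loci $\cB^s$ and $\pi^{-1}(N)$. Neither $\cB$ nor $\cB_N$ has odd cohomology. So their equivariant cohomologies are free, and restriction between them is surjective. Both claims now follow from the localization theorem.
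\end{proof}

\begin{thm}
\label{Trace}
\begin{enumerate}
\item We have $H^a(Z,\Omega_Z^p)=0$ for $a>p$.
\item The restriction map $K_0(\cB^s)\otimes_\Z\C[E]=\Tr(\cB^s\times E)\to\Tr(Z)$ is surjective.
\item For $N\in E$, the fibre of the $\C[E]$-module $\Tr(Z)$ at $N$ has dimension at most $d(N)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\mathrm{pr}\colon\cB^s\times E\to E$ be the projection. Complete the restriction morphism to a triangle
\begin{equation}
\label{triangle}
M\longrightarrow\mathrm{pr}_*\Q_{\cB^s\times E}\longrightarrow\pi_*\Q_Z\longrightarrow M[1].
\end{equation}
By equivariance, the cohomology sheaves of $M$ are local systems on each orbit $O$. By Lemma \ref{onto}, the $k$-th one is a subvariation of the constant variation $H^k(\cB^s)$. So it is zero for odd $k$, and a sum of copies of $\Q_O(-p)$ for $k=2p$.

Thus $M$ is an iterated extension of objects $j_!\Q_O(-p)[-2p]$. By Corollary \ref{orbits} and (H1), $\Phi(M)$ is connective. The image under $\Phi$ of the middle term of \eqref{triangle} is also connective. Now \eqref{flag}, \eqref{PhiZ} and the long exact sequence give (1) and (2).

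For (3), choose an $\mathfrak{sl}_2$-triple $(N,h,N^-)$ whose members have degrees $1,0,-1$; if $N=0$ we take all three to be zero. Put
\begin{equation*}
\Sigma:=N+(E\cap\ker\ad N^-).
\end{equation*}
The action $c\mapsto c^2\Ad(c^{-h})$ of $\C^\times$ contracts $\Sigma$ to $N$ and lifts to $Z_\Sigma$. The subspace $\Sigma$ is transversal to the $L$-orbit at $N$, and by contraction it is transversal to the orbits at all of its points. Since $\pi$ is $L$-equivariant, $\Sigma$ is transversal to $\pi$. By (1), (2) and Lemma \ref{slice}, restriction gives a surjection
\begin{equation}
\label{surj}
H^*(\cB^s,\C)\otimes\C[\Sigma]\longrightarrow\Tr(Z_\Sigma)=\Tr(Z)\otimes_{\C[E]}\C[\Sigma].
\end{equation}
It is obtained by applying $H^0\Phi$ to the morphism $\RG(\cB^s,\Q)\otimes\Q_\Sigma\to\pi_*\Q_{Z_\Sigma}$. This morphism is adjoint to the pullback
\begin{equation}
\label{pull}
\RG(\cB^s,\Q)\longrightarrow\RG(Z_\Sigma,\Q).
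\end{equation}

By the contraction principle, $H^*(Z_\Sigma)=H^*(\pi^{-1}(N))$. So both sides of \eqref{pull} have only even cohomology. Mixed Hodge structures have no $\operatorname{Ext}^i$ for $i\geq2$. Therefore both sides split as the sums of their cohomologies, and \eqref{pull} is determined by its effect on cohomology. By Lemma \ref{onto}, it factors through a direct summand of $\RG(\cB^s,\Q)$ of total dimension $d(N)$. Hence \eqref{surj} factors through a free $\C[\Sigma]$-module of rank $d(N)$, which proves (3).
\end{proof}

\subsection{Identification of the coherent Springer sheaf}

Every nonempty closed $G\times\C^\times$-stable subset of $G\times\g$ contains a point $(s,0)$ with $s$ semisimple. We use this twice in the next proof.

\begin{prop}
\label{gen}
The complex $\cS$ is concentrated in degree zero, where it is a maximal Cohen--Macaulay $\C[X]$-module. The map \eqref{map} is surjective. For every $x=(\varphi,N)\in X$ we have $\dim\cS(x)\leq d(N)$.
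\end{prop}

\begin{proof}
By Lemma \ref{spectral} and Theorem \ref{Trace} (1), $\cS_s$ is connective for every semisimple $s$. Let $H^a(\cS)$ be the highest nonzero cohomology of $\cS$. Its support contains some $(s,0)$, and then $H^a(\cS_s)=H^a(\cS)\otimes_{\C[G]}\C_s\neq0$. So $a\leq0$.

The cohomology of $\cS$ is supported on $X$, which has codimension $n^2$. Hence $\RHom(\cS,\C[G\times\g])$ lies in degrees $\geq n^2$. By Lemma \ref{basic} (2), $\cS$ lies in degrees $\geq0$, so it is a module. The same lemma shows that $\operatorname{Ext}^i(\cS,\C[G\times\g])=0$ for $i\neq n^2$. So $\cS$ is Cohen--Macaulay of pure dimension $n^2$. This recovers the theorem of \cite{Pro} in our case.

The spectral sequence of Lemma \ref{spectral} has no terms of positive total degree. So no nonzero differential leaves total degree zero. It follows that $\cS\otimes_{\C[G]}\C_s$ has a finite $L$-stable filtration by submodules, with one graded piece for each $p$, and that piece is a quotient of $H^p(Z,\Omega_Z^p)$. The group $L$ is reductive and acts trivially on $H^*(\cB^s)$. Therefore parts (2) and (3) of Theorem \ref{Trace} give
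\begin{equation}
\label{two}
L\text{ acts trivially on }\cS(s,0),\qquad\dim\cS(s,N)\leq d(N)\quad\text{for }N\in E.
\end{equation}

Let $\mathcal Q$ be the cokernel of \eqref{map}. By Lemma \ref{basic} (1), $\mathcal Q^G=0$. The $G$-orbit of $(s,0)$ is closed and has stabilizer $L$. As $G$ is reductive, $\mathcal Q^G$ surjects onto $\mathcal Q(s,0)^L$, which is all of $\mathcal Q(s,0)$ by \eqref{two}. So the support of $\mathcal Q$ contains no point $(s,0)$, and $\mathcal Q=0$.

It remains to bound the fibre at $x=(su,N)$, where $su$ is a Jordan decomposition. Choose a triple $(N,h,N^-)$ as in the proof of Theorem \ref{Trace}. The weights of $\ad h$ on the centralizer of $N$ are nonnegative. So $c^huc^{-h}$ has a limit $u_0$ as $c\to0$. This limit is a unipotent element of the common centralizer of $s$ and the triple. That group is reductive, so $1$ lies in the closure of the conjugacy class of $u_0$ in it. Conjugation by $c^h$ fixes $s$ and rescales $N$. Hence $(s,N)$ lies in the closure of the $G\times\C^\times$-orbit of $x$. By semicontinuity and \eqref{two}, $\dim\cS(x)\leq\dim\cS(s,N)\leq d(N)$.
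\end{proof}

\begin{thm}
\label{Comp}
As quotients of $\C[X\times_{T/S_n}T]$ we have
\begin{equation*}
\cV^I=\C[\fX]=\cS.
\end{equation*}
In particular, $\cV^I$ is a maximal Cohen--Macaulay module on $X$.
\end{thm}

\begin{proof}
By Proposition \ref{gen}, $\cS$ is the coordinate ring of a closed subscheme of $X\times_{T/S_n}T$. The underlying set of this subscheme is contained in $\fX$. It is all of $\fX$, since evaluation at a point of $\widetilde X$ gives an algebra map $\cS\to\C$.

Being maximal Cohen--Macaulay, $\cS$ embeds in the product of its localizations at the generic points of $X$. Since $X$ is reduced, each localization is a quotient of an \'etale algebra over a field. So $\cS$ is reduced, and every component of its spectrum dominates a component of $X$. This means that $\cS=\C[\fX]$ and $\fX=\fX'$. Lemma \ref{coord} finishes the proof.
\end{proof}

\subsection{Comparing the fibres and the final proof}

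\begin{thm}
\label{Final}
For every $x\in X$ there is an isomorphism
\begin{equation*}
\cV(x)\cong\Pi(x)
\end{equation*}
of representations of $\GL_n(F)$.
\end{thm}

\begin{proof}
Let $x=(\varphi,N)$. Both representations are quotients of $\Gamma$, so their $I$-invariants are quotients of $\Gamma^I=\C[T]$. By Theorem \ref{Comp}, the kernel of $\C[T]\to\cV(x)^I$ consists of the functions $h(x,-)$ with $h$ vanishing on $\fX$. By Lemma \ref{lower}, these map to zero in $\Pi(x)^I$. So we get a surjection of $\cH$-modules
\begin{equation*}
\cS(x)=\cV(x)^I\longrightarrow\Pi(x)^I.
\end{equation*}
The source has dimension at most $d(N)$ by Proposition \ref{gen}, and the target has dimension $d(N)$ by (R3). So the map is an isomorphism. Taking $I$-invariants is an equivalence on the principal block, and the theorem follows.
\end{proof}

The proof shows that two ideals of $\C[T]$ are equal. The Hecke modules involved are defined over $\Q(q^{1/2})$, and every finitely generated extension of this field embeds in $\C$. So the theorem also holds at points with values in any field extension of $\Q(q^{1/2})$.

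We end with two consequences. The first was conjectured in \cite{Hel} and proved there for $n=2$.

\begin{cor}
The functor $M\mapsto M\Lot_\cH\cV^I$, from the bounded derived category of finitely generated right $\cH$-modules to $D^b_{\rm coh}(X/G)$, is fully faithful.
\end{cor}

\begin{proof}
By \cite{BCHN}, the derived endomorphism algebra of $\cS$ on the stack $X/G$ lies in degree zero and is isomorphic to $\cH$ as a $\fZ$-algebra. By Theorem \ref{Comp}, the action of $\cH$ on $\cV^I$ therefore gives a $\fZ$-algebra endomorphism $\theta$ of $\cH$. Since $\cH$ has finite global dimension, it suffices to show that $\theta$ is invertible.

The algebra $\cH$ is free of finite rank over $\fZ$, and it becomes central simple over the fraction field. There $\theta$ is an automorphism, so it preserves the nondegenerate trace form. Hence $(\det\theta)^2=1$.
\end{proof}

The representations $\Pi(x)$, the fact (R2) and Definition \ref{DefV} make sense on every connected component of the stack of $n$-dimensional complex Weil--Deligne representations of $F$. One replaces $\Gamma$ and $\fZ$ by their versions for the corresponding Bernstein block.

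\begin{cor}
\label{blocks}
On every such component, the Emerton--Helm family has fibre $\Pi(x)$ at every point $x$.
\end{cor}

\begin{proof}
We use the reduction to the principal block in \cite{BK} and \cite[Section 5]{BCHN}. The component is a product of stacks $X_i/\GL_{n_i}$, where $X_i$ is the scheme \eqref{X} for some $n_i$ and some power of $q$. The block is equivalent to the category of modules over the tensor product of the corresponding affine Hecke algebras. These identifications match segments and parabolic induction, so $\Pi(x)$ corresponds to $\bigotimes_i\Pi(x_i)^I$.

Let $\cV'$ be the family corresponding to the external tensor product of the modules $\cV_i^I$. It is admissible and torsion free. By Theorem \ref{Final} its fibres are the $\Pi(x)$. In particular, $\fZ$ acts on it through the functions on the base.

The representation $\Gamma$ is finitely generated and projective \cite{BH,CS2}. So $\Hom(\Gamma,\cV')$ is a coherent sheaf whose fibres are the one-dimensional spaces $\Hom(\Gamma,\Pi(x))$. The base is reduced, so this sheaf is a line bundle. After twisting $\cV'$ by its inverse, we get a map $\Gamma\otimes_\fZ\cO\to\cV'$. It is surjective by (R2) and Nakayama's lemma. A torsion free quotient is determined by its generic fibres, so the twisted $\cV'$ is the Emerton--Helm family.
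\end{proof}

\end{document}
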